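\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\ins}{ins}
\DeclareMathOperator{\nei}{nei}

\begin{document}

\title[Counting polytopes and neighborly inscribed polytopes]{Counting polytopes, neighborly inscribed polytopes and Delaunay triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $d\ge4$ and put $k=\lfloor d/2\rfloor$. We prove that there are $(n!)^{k+d(k-1)+o(1)}$ labeled combinatorial types of $d$-polytopes with $n$ vertices, and that $(n!)^{k+(d-1)(k-1)+o(1)}$ of them can be inscribed in the sphere. The second expression also counts the Delaunay triangulations of $n$ points in $\RR^{d-1}$. For odd $d$ it is attained by neighborly polytopes with vertices on the boundary of any prescribed strictly convex body. For even $d\ge6$ we construct $(n!)^{k^2-3k+4-o(1)}$ such neighborly polytopes. The earlier lower bounds had exponents linear in~$d$, and the earlier upper bound for polytopes had exponent~$d^2$.
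\end{abstract}

\maketitle

\section{Introduction}

Given a convex body $K$, a polytope is \emph{$K$-inscribable} if some polytope of the same combinatorial type has all of its vertices on $\partial K$. When $K$ is a ball it is simply called \emph{inscribable}. Steinitz showed that this is a real restriction~\cite{Steinitz}, and Brown observed that stereographic projection turns inscribed polytopes into Delaunay subdivisions~\cite{Brown}. This paper asks how many inscribable polytopes there are, and how their number compares with that of all polytopes.

Fix $d\ge4$ and write $k=\lfloor d/2\rfloor$. Let $\pol(n,d)$ be the number of labeled combinatorial types of $d$-polytopes with $n$ vertices. Let $\ins(n,d)$ count the inscribable ones, and $\nei_K(n,d)$ those that are simplicial, neighborly and $K$-inscribable.

Goodman and Pollack~\cite{GoodmanPollack} and Alon~\cite{Alon} proved that $\pol(n,d)\le(n!)^{d^2+o(1)}$. In the other direction, Shemer's sewing construction~\cite{Shemer} gives superexponentially many neighborly polytopes, and Padrol's Gale sewing~\cite{Padrol} gives $(n!)^{k-o(1)}$. Gonska and Padrol~\cite{GonskaPadrol} inscribed Padrol's polytopes in every smooth strictly convex body, so that
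\[
\nei_K(n,d)\ge(n!)^{k-o(1)}.
\]
Later, Padrol, Philippe and Santos~\cite{PPS} obtained $\pol(n,d)\ge(n!)^{d-2-o(1)}$, with polytopes that are neighborly when $d$ is odd. To our knowledge these are the best bounds so far. In particular, the exponent $k$ had not been improved for inscribable polytopes or for even-dimensional neighborly polytopes.

Our main result (Corollary~\ref{cor:main}) determines the exponents of $\pol$ and $\ins$ in every dimension:
\begin{align*}
\pol(n,d)&=(n!)^{\alpha_d+o(1)},&\alpha_d&=k+d(k-1),\\
\ins(n,d)&=(n!)^{\beta_d+o(1)},&\beta_d&=k+(d-1)(k-1).
\end{align*}
Both are $d^2/2-O(d)$, so the upper bound has to be improved as well as the lower ones. For instance, there are $(n!)^{6+o(1)}$ labeled types of $4$-polytopes, and $(n!)^{5+o(1)}$ labeled types of Delaunay triangulations in~$\RR^3$.

For neighborly polytopes and any strictly convex body $K$, we prove in Theorem~\ref{thm:neighborly} that
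\[
\nei_K(n,d)\ge
\begin{cases}
(n!)^{\beta_d-o(1)}&\text{if $d\ge5$ is odd,}\\
(n!)^{k^2-3k+4-o(1)}&\text{if $d\ge6$ is even.}
\end{cases}
\]
The first bound is optimal when $K$ is a ball. The exponent in the second has the right order of growth in $d$, but it is asymptotically half of our upper bound, and we do not close this gap. For neighborly $4$-polytopes we do not improve on~\cite{GonskaPadrol}. The first few exponents are as follows.
\[
\begin{array}{l|ccccccc}
d&4&5&6&7&8&9&10\\\hline
\text{lower bound for $\pol$ in \cite{PPS}}&2&3&4&5&6&7&8\\
\text{exact value for $\pol$}&6&7&15&17&28&31&45\\\hline
\text{lower bound for $\ins$ and $\nei_K$ in \cite{GonskaPadrol}}&2&2&3&3&4&4&5\\
\text{exact value for $\ins$}&5&6&13&15&25&28&41\\
\text{lower bound for $\nei_K$ here}&-&6&4&15&8&28&14
\end{array}
\]

The two summands of $\alpha_d$ and $\beta_d$ have a simple meaning. The rough position of a vertex can be chosen in about $n^k$ ways. After that, the face lattice can distinguish about $n^{k-1}$ values of each of its coordinates, of which there are $d$ in general and $d-1$ on the sphere. Our constructions use a small set of auxiliary vertices to measure the coordinates of the others. Fixing a small configuration and adding many points to it is a known strategy for counting algebraically defined graphs and order types~\cite{Sauermann,ACGG}. The difficulty here is to make all the measurements visible on the convex hull. The upper bound combines the sign pattern method of~\cite{GoodmanPollack,Alon} with tools from range searching.

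\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$. Faces are identified with their sets of vertex labels, and two polytopes have the same \emph{labeled combinatorial type} if they have the same faces. A $d$-polytope is \emph{neighborly} if any $\lfloor d/2\rfloor$ vertices form a face. Implicit constants may depend on~$d$.

If the vertices of a polytope are perturbed slightly, then every face that is a simplex remains a face, and every new facet is contained in an old one. We use this without further comment.

It is often convenient to replace a point $p\in\RR^d$ by a positive multiple of the vector $(1,p)$. A \emph{face} of a finite vector configuration is the zero set of a linear functional that is nonnegative on the configuration. It is a \emph{facet} if it spans a hyperplane.

We call a configuration in $\RR^{2k+1}$ \emph{balanced} if any $2k+1$ of its vectors form a basis, and the linear dependence among any $2k+2$ of them has $k+1$ coefficients of each sign. Two vectors are \emph{twins} if they have opposite signs in each of these dependences that involves both.

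\begin{lemma}\label{lem:faces}
In a balanced configuration in $\RR^{2k+1}$, let $T$ be a union of at most $k$ sets, each of which is a single vector or a pair of twins. Then $T$ is a face.
\end{lemma}

\begin{proof}
Otherwise Farkas' lemma gives a nonzero dependence whose negative coefficients all lie on $T$. Decomposing it conformally into circuits, we may assume that it involves exactly $2k+2$ vectors. It then has $k+1$ negative coefficients, but each of the given sets carries at most one.
\end{proof}

In particular, for $k\ge1$ a balanced configuration can be rescaled to the vertex set of a simplicial neighborly $2k$-polytope.

We need three results from the literature. The first is Shemer's rigidity theorem.

\begin{theorem}[{\cite[Theorem~2.12]{Shemer}}]\label{thm:rigid}
The labeled combinatorial type of a neighborly $2k$-polytope determines that of the convex hull of every subset of its vertices. Consequently, it determines the orientations of all $(2k+1)$-tuples of vertices up to a common sign.
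\end{theorem}

The second is Warren's theorem~\cite{Warren}, in the form due to Pollack and Roy~\cite{PollackRoy}; see also \cite[Theorem~6.2.1]{MatousekBook}.

\begin{theorem}\label{thm:signs}
Let $M\ge v\ge2$. Any $M$ real polynomials of degree at most $D$ in $v$ variables take at most $(50DM/v)^v$ sign patterns in $\{-,0,+\}^M$.
\end{theorem}

The third is the Upper Bound Theorem~\cite{McMullen}, by which a simplicial $d$-polytope with $r$ vertices has $O(r^k)$ facets. Pulling the vertices of a polytope does not decrease its number of complete flags, and polarity preserves that number. Hence a $d$-polytope with at most $r$ facets has $O(r^k)$ complete flags, and each of its pulling triangulations has $O(r^k)$ simplices.

\section{Cylinders}

All our polytopes are inscribed by means of the following observation. A convex body is \emph{strictly convex} if its boundary contains no segment. Smoothness will not be needed.

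\begin{lemma}\label{lem:cylinder}
Let $K\subset\RR^e\times\RR^{d-e}$ be a strictly convex body with the origin in its interior, and let $K_0=K\cap\RR^e$. Every finite set $A\subset\partial K_0\times\RR^{d-e}$ has arbitrarily small perturbations that are in general position and lie on the boundary of an affine image of~$K$.
\end{lemma}

\begin{proof}
Let $K_\lambda=\{(x,\lambda z):(x,z)\in K\}$ for $\lambda\ge1$. An interior point of $K_0\times\RR^{d-e}$ belongs to $K_\lambda$ for all large $\lambda$, and an exterior point lies outside $K_\lambda$ for all large $\lambda$. So $\partial K_\lambda$ passes arbitrarily close to every point of $A$. By strict convexity, no open piece of $\partial K_\lambda$ is covered by finitely many hyperplanes. We can therefore choose the new points one at a time in general position.
\end{proof}

For $e=1$ the lemma applies, after an affine transformation, to every configuration contained in two parallel hyperplanes. For $e=2$ and $K$ a ball, it applies to every configuration on the parabolic cylinder $\{(x,y,z):y=x^2\}$, after the projective transformation $(x,y,z)\mapsto(2x,1-y,z)/(1+y)$.

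\section{Liftings and sewing}

\subsection{Lexicographic liftings}

The first lemma is a version of the double lexicographic lifting of \cite{Padrol,GonskaPadrol} that keeps track of twins.

\begin{lemma}\label{lem:lift}
Let $a_1,\dots,a_n\in\RR^{2j-1}$ be balanced, and put $\hat a_i=(a_i,x_i,y_i)$. Assume that $x_i=y_i=0$ for $i<2j$. For $i\ge2j$, assume that $x_i$ and $y_i$ are positive, and that in both sequences $(x_i)$ and $(y_i/x_i)$ the ratio of each term to the previous one is large enough. Then
\[
\hat a_1,\dots,\hat a_n,\quad Y=(0,0,1),\quad Z=(0,-1,0)
\]
is a balanced configuration in $\RR^{2j+1}$. The vectors $Y,Z$ are twins, and consecutive twins $a_i,a_{i+1}$ lift to twins.
\end{lemma}

\begin{proof}
Take $2j+1$ of the vectors in the listed order and expand their determinant along the last two rows. The term that uses the last two columns dominates, and its $2\times2$ minor is positive. So the determinant has the same sign as that of the first $2j-1$ vectors before lifting.

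Now take $2j+2$ vectors. By Cramer's rule, the first $2j$ coefficients of their dependence have the signs of the corresponding dependence in $\RR^{2j-1}$, and the last three coefficients alternate in sign. All claims follow.
\end{proof}

\subsection{Sewing along a curve}

Next we attach a small piece of a moment curve. For a single point this is a form of sewing~\cite{Shemer}, written as a lexicographic extension as in \cite[Section~3]{Padrol}. What we will exploit is the estimate in part~(iii).

\begin{lemma}\label{lem:sew}
Let $k\ge2$, and let $B\subset\RR^{2k+1}$ be balanced, with disjoint pairs of twins $\{e_0,e_1\},\dots,\{e_{2k},e_{2k+1}\}$. Let $S$ be a finite set of positive numbers, and put
\[
\gamma(s)=\sum_{i=0}^{2k}(-\eps s)^ie_i .
\]
The following hold for all small enough $\eps>0$.
\begin{enumerate}[(i)]
\item $B\cup\gamma(S)$ is balanced, and the given pairs are still twins.
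\item If a facet of $B$ meets each given pair in $0$ or $2$ vectors, then it remains a facet.
\item Let $\{e_0,\dots,e_{2k-3},p,p'\}$ be a facet of $B$ with functional $\ell$, where $p$ and $p'$ lie in none of the given pairs. Let $D$ be a union of $k-1$ disjoint pairs of consecutive elements of $S$. Then $\gamma(D)\cup\{p,p'\}$ is a facet of $B\cup\gamma(S)$. Its functional $f$ can be scaled so that, as $\eps\to0$,
\[
f\to\ell\qquad\text{and}\qquad f(e_0)\sim\eps^{2k-2}\,\ell(e_{2k-2})\prod_{s\in D}s .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Consider a determinant whose columns are $\gamma(s_1),\dots,\gamma(s_l)$, with $s_1<\dots<s_l$, followed by a set $T\subset B$. Let $i_1<\dots<i_l$ be the smallest indices with $e_i\notin T$. Generalized Vandermonde determinants are positive, so the sign is found by replacing each $\gamma(s_a)$ with $(-1)^{i_a}e_{i_a}$. The same rule results if the points are added one at a time, by decreasing $s$, each with a much smaller $\eps$ than the one before. It is therefore enough to add a single vector $\gamma(s)$.

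We must show that in every basis $T\subset B$ the signs of the coordinates of $\gamma(s)$ add up to $1$, and are opposite on each given pair contained in $T$. This is clear for $T=\{e_0,\dots,e_{2k}\}$. Otherwise, let $i$ be the first index with $e_i\notin T$, and write $e_i=\sum_{t\in T}c_tt$. The signs of the $c_t$ add up to $1$ and are opposite on twins. The coordinate of $\gamma(s)$ has sign $(-1)^l$ at $e_l$ for $l<i$, and the sign of $(-1)^ic_t$ at every other $t\in T$.

If $i$ is even, the claim follows at once. If $i$ is odd, then $c_{e_{i-1}}>0$ because $e_{i-1}$ and $e_i$ are twins. So the signs of the $c_t$ outside $\{e_0,\dots,e_{i-1}\}$ add up to $0$, and the claim follows again.

(ii) The first $e_i$ on which the functional of the facet does not vanish has even index. Hence the functional is positive on $\gamma(S)$.

(iii) The span of $\gamma(D)$ tends to that of $e_0,\dots,e_{2k-3}$. So there is a functional $f$ that vanishes on $\gamma(D)\cup\{p,p'\}$ and tends to $\ell$. The polynomial $f(\gamma(s))$ is the product of $g(s)=\prod_{s'\in D}(s-s')$ and a polynomial of degree at most two. Comparing the three highest coefficients gives
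\[
\eps^{2-2k}f(\gamma(s))\longrightarrow\ell(e_{2k-2})\,g(s)
\]
coefficientwise. Now $g$ is positive on $S\setminus D$, and its coefficients alternate strictly in sign. Hence $f$ is positive on $\gamma(S\setminus D)$ and on $e_0,\dots,e_{2k-3}$. It is positive on the remaining vectors other than $p,p'$ because $\ell$ is. Setting $s=0$ gives the estimate.
\end{proof}

\subsection{Cayley polytopes}

With one extra dimension, the face lattice can record metric information about the facets of a balanced configuration.

\begin{lemma}\label{lem:cayley}
Let $k\ge2$, and let $B\subset\RR^{2k+1}$ be balanced, with disjoint pairs of twins $\{w_0,w_1\},\dots,\{w_{2k},w_{2k+1}\}$. Let $B'$ consist of the other vectors of $B$, and assume $|B'|>2k$. Let $\cM$ be a finite nonempty set of positive numbers. Then there is a neighborly $(2k+1)$-polytope $P$, whose vertices are labeled by $B'\cup\cM$ and lie in two parallel hyperplanes, with the following properties for every $2k$-subset $F\subset B'$.
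\begin{enumerate}[(i)]
\item If $F\cup\{\mu\}$ lies in a facet of $P$ for some $\mu\in\cM$, then $F$ is a facet of~$B'$.
\item Suppose that $F$ is a facet of $B$ with functional $f$, and that a unique $\mu\in\cM$ is nearest to $f(w_1)/f(w_2)$. Then the facets of $P$ containing $F$ are $B'$ and $F\cup\{\mu\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:faces}, $\{w_1,w_2\}$ is a face of $B$. Let $f^*$ be its functional, and rescale all other vectors so that $f^*=1$ on them. Put $\eta_1=1$ and $\eta_i=\eta^{i-2}$ for $i\ge2$, where $\eta>0$ is small, and define
\[
c(\mu)=w_0-2\mu w_1+\mu^2w_2+\sum_{i=3}^{2k}\eta_i\mu^i(w_i-w_0).
\]
Let $P\subset\{f^*=1\}\times\RR$ be the convex hull of $B'\times\{0\}$ and $c(\cM)\times\{1\}$.

Let $T\subseteq B'$ and $\emptyset\ne J\subseteq\cM$. Then $T\cup J$ is a face of $P$ exactly when some functional $f$ is nonnegative on $B'$ with zero set $T$, and $f(c(\mu))$ is minimal precisely for $\mu\in J$. This gives~(i). It also gives~(ii), because
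\begin{equation}\label{eq:parabola}
f(c(\mu))=f(w_0)-2\mu f(w_1)+\mu^2f(w_2)+O(\eta).
\end{equation}

It remains to show that $T\cup J$ is a face whenever $|J|=r$ and $|T|\le k-r$. For $r=0$ this follows from Lemma~\ref{lem:faces}. For $J=\{\mu\}$, both $T\cup\{w_1\}$ and $T\cup\{w_2\}$ are faces of $B$. Some positive combination $f$ of their functionals has $f(w_1)/f(w_2)=\mu$, and \eqref{eq:parabola} applies.

Let $r\ge2$. The set $T'=T\cup\{w_0,\dots,w_{2r-1}\}$ is a linearly independent face of $B$. Let $f_{2r}$ be a functional defining it, with $f_{2r}(w_{2r})=1$. For $1\le i<2r$, let $f_i$ be a functional that is $1$ on $w_i$ and $0$ on the rest of $T'$. As $\eta\to0$, the functions $\varphi_i(\mu)=f_i(c(\mu))/\eta_i$ tend to $-2\mu,\mu^2,\dots,\mu^{2r}$.

Write $\prod_{\mu'\in J}(\mu-\mu')^2$ as a combination of $1$ and these limits. Polynomials of degree less than $r$ interpolate arbitrary values on $J$. So, after changing the coefficients by $o(1)$, we obtain a function $a_0+\sum_{1\le i<2r}a_i\varphi_i+\varphi_{2r}$ that vanishes on $J$ and is positive on $\cM\setminus J$. The functional
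\[
f=f_{2r}+\sum_{1\le i<2r}a_i\frac{\eta_{2r}}{\eta_i}f_i=f_{2r}+O(\eta)
\]
is then as required.
\end{proof}

\subsection{Twisted liftings}

In an iterated lexicographic lifting of a polygon, with a fixed order, the orientation of a simplex is that of its first three vertices. We now merge the lowest and the highest levels of a lifting. The relevant triple then depends on the signs of two long sums. This mechanism is modeled on the relative squeezed balls with which Novik and Zheng build neighborly spheres~\cite{NovikZheng}.

Let $k\ge3$. Let $z(1),\dots,z(n)\in\{1\}\times\RR^2$ be the vertices of a convex polygon, in any order, and let $[abc]$ be the sign of $\det(z(a),z(b),z(c))$. Convex position means that
\begin{equation}\label{eq:cocycle}
[bce]-[ace]+[abe]-[abc]=0
\end{equation}
for all distinct $a,b,c,e$. Let $\rho_1,\dots,\rho_k\colon[n]\to\RR$ be strictly increasing functions such that no sum $\rho_1(s_1)+\dots+\rho_k(s_k)$ vanishes. Put $r_i=r_i(t)=R^{\rho_1(t)+\dots+\rho_i(t)}$. The \emph{twisted lifting} consists of the vectors
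\[
a(t)=\bigl((1,t)+r_k\,(1,t-n),\ \ r_1\,z(t),\ \ r_2\,(1,t),\ \dots,\ r_{k-1}\,(1,t)\bigr)\in\RR^{2k+1}.
\]
For $t_1<\dots<t_{2k+1}$, define
\[
\Phi=\rho_1(t_2)+\sum_{i=2}^k\rho_i(t_{2i+1}),\qquad
\Psi=\rho_1(t_1)+\sum_{i=2}^k\rho_i(t_{2i}),
\]
and note that $\Psi<\Phi$.

\begin{proposition}\label{prop:twist}
For large $R$, the sign of $\det(a(t_1),\dots,a(t_{2k+1}))$ is
\begin{equation}\label{eq:chi}
\chi=\begin{cases}
[t_3t_4t_5]&\text{if }\Phi<0,\\
[t_2t_3t_4]&\text{if }\Psi<0<\Phi,\\
[t_1t_2t_3]&\text{if }0<\Psi.
\end{cases}
\end{equation}
The twisted lifting is balanced, and the neighborly $2k$-polytope that it defines is $K$-inscribable for every strictly convex body $K\subset\RR^{2k}$.
\end{proposition}

\begin{proof}
Expand the determinant along its blocks of rows, and split the first block into its two summands. The terms correspond to assignments of the points to levels $0,\dots,k$. Level $1$ receives three points, each of the levels $2,\dots,k-1$ receives two, and the levels $0$ and $k$ receive two in total. A point $t$ on level $i$ contributes the factor $r_i(t)$, where $r_0=1$.

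Fix the number $e$ of points on level $0$. Since the $\rho_i$ are strictly increasing, the monotone assignment is the only one with the largest exponent of $R$. For $e=2,1,0$, its coefficient has sign $[t_3t_4t_5]$, $[t_2t_3t_4]$ and $[t_1t_2t_3]$, respectively. In the case $e=1$, an odd permutation of the columns compensates for the negative minor $t_{2k+1}-n-t_1$. The exponent grows by $\Phi$ from $e=2$ to $e=1$, and by $\Psi$ from $e=1$ to $e=0$. This proves~\eqref{eq:chi}.

Now take $2k+2$ points and call them $0,\dots,2k+1$ in increasing order. Let $\chi_l,\Phi_l,\Psi_l$ refer to the tuple that omits $l$. We must show that $\Sigma=\sum_l(-1)^l\chi_l$ vanishes. The definitions give
\begin{gather*}
\Phi_0=\Phi_1>\Phi_2=\Phi_3=\Phi_4>\Phi_5=\Phi_6>\dots>\Phi_{2k-1}=\Phi_{2k}>\Phi_{2k+1},\\
\Phi_{2k+1}=\Psi_0>\Psi_1=\Psi_2=\Psi_3>\Psi_4=\Psi_5>\dots>\Psi_{2k}=\Psi_{2k+1}.
\end{gather*}
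If all these numbers are negative, then $\Sigma=[345]-[245]+[235]-[234]=0$. We let the groups of equal numbers become positive one after another, and check with \eqref{eq:cocycle} that $\Sigma$ does not change.
\begin{itemize}
\item At $\Phi_0=\Phi_1$, both $\chi_0$ and $\chi_1$ change from $[345]$ to $[234]$.
\item At $\Phi_2=\Phi_3=\Phi_4$, the sum $\chi_2-\chi_3+\chi_4$ changes from $[345]-[245]+[235]$ to $[134]-[124]+[123]$. Both equal $[234]$.
\item At $\Phi_{2i-1}=\Phi_{2i}$ with $i\ge3$, and at $\Phi_{2k+1}=\Psi_0$, two terms with indices of opposite parity change from $[234]$ to $[123]$.
\item At $\Psi_1=\Psi_2=\Psi_3$, the sum $\chi_1-\chi_2+\chi_3$ changes from $[234]-[134]+[124]$ to $[023]-[013]+[012]$. Both equal $[123]$.
\item At $\Psi_{2i}=\Psi_{2i+1}$ with $i\ge2$, both terms change from $[123]$ to $[012]$.
\end{itemize}
Hence the configuration is balanced.

Finally, the vectors $a(t)/r_1(t)$ form a point configuration that projects onto the polygon. By \eqref{eq:chi}, the cyclic order of the polygon is all that matters about it. So we may draw the polygon on the boundary of a plane section of $K$ and apply Lemma~\ref{lem:cylinder}.
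\end{proof}

\section{The constructions}

Each construction has $N$ \emph{free} vertices and $O(m)$ auxiliary ones, and it depends on an \emph{input} taken from a finite set. The auxiliary vertices carry fixed labels. Parameters that must be large or small are chosen once, so as to work for all inputs.

\subsection{Neighborly polytopes of odd dimension}

\begin{construction}\label{con:odd}
Let $d=2k+1\ge5$ and $m\ge2$, and let $K\subset\RR^d$ be a strictly convex body. The input consists, for each $j\in[k]$, of a linear order $\sigma_j$ of the $N$ free labels and two strictly increasing sequences $(u_{jt})_{t=0}^N$ and $(v_{jt})_{t=0}^N$ of integers in $[1,m^k/2]$.

\smallskip
\emph{Step 1: lifting.} We build balanced configurations $B_j\subset\RR^{2j+1}$, consisting of the free vectors and pairs of twins $\pi_0,\dots,\pi_j$. Vectors keep their names when lifted. All $N+2$ vectors of $B_0$ are equal to $(1)$.

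Given $B_{j-1}$, let $\{W_j,W_j'\}$ be the pair $\pi_0$ if $j<k$, with $W_j=W_1$, and the pair $\pi_{k-1}$ if $j=k$. The other $j-1$ pairs form a face by Lemma~\ref{lem:faces}. Let $g$ be its functional, with $g(W_j)=1$. For a large number $R_j>16$, put
\[
\ell_{jt}(a,x,y)=g(a)-R_j^{-u_{jt}}\,x+R_j^{-u_{jt}-v_{jt}}\,y .
\]
Order $B_{j-1}$ by listing these $j-1$ pairs, then $W_j$ and $W_j'$, and then the free vectors according to $\sigma_j$. Lift $W_j'$ with $(x,y)=(1,1)$ and the vectors before it with $(0,0)$. Lift the $t$-th free vector $a$ with the solution of $\ell_{j,t-1}=\ell_{jt}=0$. As $R_j\to\infty$, this solution satisfies
\begin{equation}\label{eq:xy}
x\sim g(a)R_j^{u_{jt}},\qquad y\sim g(a)R_j^{u_{jt}+v_{j,t-1}} .
\end{equation}
So Lemma~\ref{lem:lift} applies. It yields $B_j$, with the new pair $\pi_j=\{Y_j,Z_j\}$.

Extend $\ell_{jt}$ to $\RR^{2k+1}$ by ignoring the later coordinates. Let $E_j$ be the union of the $k-1$ pairs of $B_k$ other than $\pi_j$ and $\{W_j,W_j'\}$. For $1\le t<N$, it follows from \eqref{eq:xy} that $\ell_{jt}$ defines a facet of $B_k$. This facet consists of $E_j$ and the free vectors in positions $t$ and $t+1$ of $\sigma_j$. Moreover,
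\begin{equation}\label{eq:values}
\ell_{jt}(W_j)=1,\qquad\ell_{jt}(Z_j)=R_j^{-u_{jt}},\qquad\ell_{jt}(Y_j)=R_j^{-u_{jt}-v_{jt}} .
\end{equation}

\smallskip
\emph{Step 2: sewing.} Put $(b_j,b_j')=(W_1,Y_k)$ for $j<k$, and $(b_k,b_k')=(Y_k,W_1)$. Then $b_j'\in E_j$ and $b_j\in\{W_j,Y_j\}$. For $e\in\{W_j,Y_j,Z_j\}\setminus\{b_j\}$, write
\[
\ell_{jt}(e)/\ell_{jt}(b_j)=R_j^{\,z(j,t,e)}.
\]
By \eqref{eq:values}, the two numbers $z(j,t,e)$ are integers of absolute value at most $m^k$, and together they determine $u_{jt}$ and $v_{jt}$.

The sets $H_i=\{2m^i,3m^i,\dots,(m+1)m^i\}$, for $0\le i\le k-2$, are disjoint. Their sum $H=H_0+\dots+H_{k-2}$ consists of $m^{k-1}$ consecutive integers in $[0,3m^{k-1}]$. For each of the $2k$ choices of $(j,e)$ in turn, apply Lemma~\ref{lem:sew} to the pairs $\pi_0,\dots,\pi_k$, listed so that
\[
e_0=b_j',\qquad\{e_0,\dots,e_{2k-3}\}=E_j,\qquad e_{2k-2}=e .
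\]
Use a small $\eps=\eps_{je}$ and the set
\[
S=\bigl\{\tfrac12R_j^{h/2},\ 2R_j^{h/2}\ :\ h\in H_0\cup\dots\cup H_{k-2}\bigr\}.
\]
Call the final configuration $B$.

Each $h\in H$ selects $k-1$ pairs of consecutive elements of $S$, with total product $R_j^h$. By parts (ii) and (iii) of the lemma, the corresponding vectors form a facet $F(j,t,e,h)$ of $B$ together with the free vectors in positions $t$ and $t+1$ of $\sigma_j$. Its functional $f$ satisfies
\begin{equation}\label{eq:ratio}
\frac12<\frac{f(b_j')/f(b_j)}{\eps_{je}^{2k-2}\,R_j^{\,z(j,t,e)+h}}<2 .
\end{equation}
We call $f(W_1)/f(Y_k)$ the \emph{reading} of this facet.

\smallskip
\emph{Step 3: recording.} The \emph{thresholds} are the numbers
\[
\eps_{je}^{2k-2}\,R_j^{\,im^{k-1}+1/2},\qquad i\in\mathbb Z,\quad|i|\le m+3,
\]
for $j=k$, and the inverses of these numbers for $j<k$. Move each threshold slightly so that it differs from all readings of all inputs. Let $\cM$ contain two generic numbers very close to each threshold, one on either side. Then every reading has a unique nearest element of $\cM$, and readings separated by a threshold have different nearest elements.

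Apply Lemma~\ref{lem:cayley} to $B$ and $\cM$, with the pairs $\pi_0,\dots,\pi_k$ and with $w_1=W_1$ and $w_2=Y_k$. Then apply Lemma~\ref{lem:cylinder}. The result is a simplicial neighborly $K$-inscribable $d$-polytope with $N+O(m)$ vertices.
\end{construction}

\begin{proposition}\label{prop:odd}
At most $(2N)^k$ inputs of Construction~\ref{con:odd} give the same labeled combinatorial type.
\end{proposition}

\begin{proof}
Fix $j$, $e$ and $h$, and let $D$ be the set of $2k-2$ sewn vertices common to all $F(j,t,e,h)$. Join two free labels $p,p'$ if $D\cup\{p,p',\mu\}$ is a facet for some $\mu\in\cM$. This graph depends only on the type. By Lemma~\ref{lem:cayley}(ii) it contains $\sigma_j$ as a Hamiltonian path. By Lemma~\ref{lem:cayley}(i) its degrees are at most two, since $D\cup\{p\}$ lies in at most two facets of $B'$. So the type leaves at most $2N$ possibilities for each $\sigma_j$.

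Consider two different inputs with the same orders. For some $(j,t,e)$ they have values $z<z'$ of $z(j,t,e)$. Choose $h\in H$ so that $z+h=im^{k-1}$ for an integer $i$. Then $|i|\le m+3$, and by \eqref{eq:ratio} a threshold separates the two readings of $F(j,t,e,h)$. The unique $\mu\in\cM$ that completes this set to a facet is therefore different in the two polytopes.
\end{proof}

\subsection{Neighborly polytopes of even dimension}

\begin{construction}\label{con:even}
Let $d=2k\ge6$, $m\ge2k$ and $X=m^{k-1}$. Divide $[n]$ into consecutive \emph{runs}
\[
A_1,\dots,A_{k-2},\quad I,\quad A_2',\dots,A_k',
\]
each followed by two further elements, its \emph{spacers}. The run $I$ has $N$ elements, $A_k'$ has $4km+1$, and every other run has $m$.

For $i<k$, fix outside $I$ a nondecreasing integer function $\rho_i$ that is at most $0$ before $I$ and at least $X$ after $I$. We require it to take the values
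\[
-X+hm^{i-1}\ \text{ on }A_i,\qquad X+hm^{i-2}\ \text{ on }A_i'\qquad(0\le h<m),
\]
whenever these runs exist. Let $\rho_k$ take the values $\frac12+hm^{k-2}$, for $|h|\le2km$, in increasing order on $A_k'$. Extend it by its least value before $A_k'$ and by its greatest value after $A_k'$.

The input consists of a distribution of the free labels on $I$, a permutation of $I$, and nondecreasing functions $\rho_1,\dots,\rho_{k-1}\colon I\to\{0,\dots,X\}$.

Place $[n]$ counterclockwise on a convex polygon in the natural order, with two exceptions. The first spacer of each run is moved to just before that run, and $I$ is rearranged by the given permutation. Add a tiny positive multiple of $t$ to each $\rho_i(t)$, and take the twisted lifting.
\end{construction}

\begin{proposition}\label{prop:even}
At most two inputs of Construction~\ref{con:even} give the same labeled combinatorial type.
\end{proposition}

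\begin{proof}
By Theorem~\ref{thm:rigid}, it suffices to recover the input from the orientations of the labeled tuples. We use~\eqref{eq:chi}.

Take $2k-1$ elements of $A_1$ followed by two free elements $p,q$. Here $\Phi<0$, so the orientation is positive exactly when $p$ precedes $q$. This recovers the labels on $I$.

Next take free elements $p<q$ followed by the last $2k-1$ elements of $A_k'$. Here $\Psi>0$, so the orientation is $[p\,q\,t_3]$. This recovers the permutation.

Finally, let $p\in I$ and $l<k$. Choose $s_i\in A_i$ for $i<l$, put $s_l=p$, and choose $s_i\in A_i'$ for $i>l$. Let $t_1=s_1$, and let $t_2,t_3$ be the spacers of its run. For $i\ge2$, let $t_{2i}=s_i$, and let $t_{2i+1}$ be the second spacer of its run. The first five elements appear on the polygon in the order $t_2,t_1,t_3,t_4,t_5$. So the orientation is negative exactly when $\Psi=\sum_i\rho_i(s_i)$ is positive. Up to the tiny perturbation,
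\[
\Psi=\rho_l(p)+(k-2l)X+h'+hm^{k-2}+\tfrac12 ,
\]
where we can choose any integers $0\le h'<m^{k-2}$ and $|h|\le2km$. These signs determine $\rho_l(p)$.
\end{proof}

\subsection{Polytopes that need not be neighborly}

Let $k\ge2$. We write the points of $\RR^{2k}$ as $p=(p^1,\dots,p^k)$ with $p^j\in\RR^2$, and put $\omega(t)=(t,t^2)$.

\begin{construction}\label{con:all}
Fix an integer $L\ge3$. Let $m$ be large, and put $N=Lm$ and $\delta=(L+1)^2/m^{k-1}$. Let $M$ be large in terms of $L$ and $m$, and put $c_b=M+10Lb$ for $b\in[m]$. For each $j\in[k]$, let the numbers $s_{ij}$ with $i\ne j$ be $\delta,\delta m,\dots,\delta m^{k-2}$ in some order. Let $G=\{\pm\frac12,\pm\frac32,\dots,\pm(m+\frac12)\}$. The configuration $A$ has three kinds of points.
\begin{enumerate}[1.]
\item \emph{Dials.} For each $i\in[k]$ and each $a=\nu\pm\frac14$ with $\nu\in G$, there is a point with $p^i=\omega(M^4/a)$ and all other components zero.
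\item \emph{Probes.} For each $j\in[k]$ and $b\in[m]$, there are two points $r_-$ and $r_+$ with
\[
r_-^j=\omega(c_b),\qquad r_+^j=\omega(c_b+L+1),\qquad r_\pm^i=\omega(\mp s_{ij}M^2/2)\quad(i\ne j).
\]
We call them the probes of block $b$ in plane $j$.
\item \emph{Free points.} For each $j$, the input gives a bijection between the $N$ free labels and the \emph{slots} $(b,l)\in[m]\times[L]$. The point in slot $(b,l)$ has
\[
p^j=\omega(c_b+l+\xi)+(0,\zeta).
\]
The \emph{offsets} $\xi,\zeta$ depend on $(j,b,l)$ and are also part of the input. They are multiples of $4\delta$ of absolute value at most $1/100$, and they vanish for $l\in\{1,L\}$.
\end{enumerate}
\end{construction}

There are $(L+6k)m+4k$ points, and all of them are vertices of $\conv A$. Indeed, each point has a component $p^j$ whose abscissa $t$ is at distance at least $0.9$ from the abscissas of all other points in that plane. It is then the unique minimizer of $y-2tx$ in that plane. Further dials with larger values of $\nu$ can be added without affecting any argument below.

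\begin{proposition}\label{prop:all}
Perturb each configuration of Construction~\ref{con:all} slightly into general position. Then at most $(2N)^{km}$ inputs give the same labeled combinatorial type.
\end{proposition}

\begin{proof}
We first describe a family of facets. Fix $j$, and let $p,p'$ occupy consecutive slots of a block $b$ in plane $j$. Let $q(x,y)=y-\lambda x-\lambda'$ vanish at their $j$-th components, and let $t<t'$ be the abscissas of these components. Then $q(\omega(x))$ differs from $(x-t)(x-t')$ by an affine function whose absolute value at $t$ and $t'$ is at most $1/100$. Consequently, if $x$ is at distance $D\ge0.9$ from $[t,t']$ and $|\zeta|\le1/100$, then
\begin{equation}\label{eq:q}
D^2\le q\bigl(\omega(x)+(0,\zeta)\bigr)\le(D+1)^2 .
\end{equation}
Evaluated on $j$-th components, $q$ is therefore positive at the other free points. It lies in $[0.8,(L+1)^2]$ at the two probes $r_\pm$ of block $b$, and it exceeds $(L+1)^2$ at the other probes of plane $j$. None of these values depends on $M$.

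For $\nu=(\nu_i)_{i\ne j}\in G^{k-1}$, put $\theta(\nu)=\sum_{i\ne j}\nu_is_{ij}$. Expansion in base $m$ shows that every open subinterval of $[-(L+1)^2,(L+1)^2]$ of length $2\delta$ contains a value of $\theta$. Let $D_\nu$ consist of the dials $\nu_i\pm\frac14$ in the planes $i\ne j$, and put
\[
\phi(w)=\sum_{i\ne j}\Bigl(-\frac{2\nu_i\,x_i}{M^4}+\frac{(\nu_i^2-\frac1{16})\,y_i}{M^8}\Bigr),\qquad\text{where }w^i=(x_i,y_i).
\]
The affine functions that vanish on $D_\nu$ are exactly those of the form
\[
f(w)=\tilde q(w^j)+\tilde q(0)\,\phi(w),
\]
with $\tilde q$ affine on $\RR^2$. Such an $f$ vanishes at a free point $w$ if and only if $\tilde q$ vanishes at $w^j/(1+\phi(w))$. Since $\phi(w)=O(M^{-3})$ as $M\to\infty$, this rescaling changes the offsets of $w^j$ by $o(1)$.

So $D_\nu\cup\{p,p'\}$ spans a hyperplane $f=0$, where $\tilde q$ arises from $q$ by changing the offsets by $o(1)$. In particular, $\tilde q(0)\sim M^2$. The values of $f$ on $A$ are as follows.
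\begin{itemize}
\item At a dial $a$ of a plane $i\ne j$, it is $\tilde q(0)\bigl((a-\nu_i)^2-\frac1{16}\bigr)/a^2$. This is positive outside $D_\nu$.
\item At the dials of plane $j$, and at the probes of the other planes, it tends to $+\infty$.
\item At a free point $w$, it tends to $q(w^j)$.
\item At a probe $r_\pm$ of any block in plane $j$, it tends to $q(r_\pm^j)\pm\theta(\nu)$.
\end{itemize}
Suppose that $|\theta(\nu)|\le(L+1)^2$, and consider the two numbers
\begin{equation}\label{eq:test}
q(r_-^j)-\theta(\nu)\qquad\text{and}\qquad q(r_+^j)+\theta(\nu)
\end{equation}
for the probes of block $b$. If both are positive, then $D_\nu\cup\{p,p'\}$ is a facet. If one is negative, then its hyperplane has points strictly on both sides. Both conclusions survive the perturbation.

Now we recover the input. Choose $\nu$ with $|\theta(\nu)|<\delta$, and join two free labels if they form a facet with $D_\nu$. This graph has degrees at most two and contains each of the $m$ blocks as a path. So the type leaves at most $(2N)^m$ possibilities for the $j$-th bijection.

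Consider two different inputs with the same bijections. Some slot $(b,l)$ of some plane $j$, with $1<l<L$, holds different points $z,z'\in\RR^2$. Either their abscissas differ by at least $4\delta$, or their abscissas agree and their ordinates differ by at least $4\delta$. In the first input, the two functions $q$ that vanish at $z$ and at a neighboring slot have slopes $\lambda$ that differ by at least $1$. So one of them satisfies $|q(z')|\ge2\delta$.

Let $q'$ be the corresponding function of the second input. Then $q'(z')=0$, and $q-q'$ is an affine function of $x$ alone. Hence $|q-q'|\ge2\delta$ at one of the two probes $r_\pm$ of the block. Choose $\nu$ so that $\mp\theta(\nu)$ lies strictly between $q(r_\pm^j)$ and $q'(r_\pm^j)$. For this probe, the number in \eqref{eq:test} has different signs in the two inputs. For the other probe it is positive in both. So the same set of labels is a facet in exactly one of the two polytopes.
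\end{proof}

\section{Lower bounds}

\begin{theorem}\label{thm:neighborly}
Let $K\subset\RR^d$ be a strictly convex body.
\begin{enumerate}[(i)]
\item If $d=2k+1\ge5$, then $\nei_K(n,d)\ge(n!)^{\beta_d-o(1)}$, where $\beta_d=2k^2-k$.
\item If $d=2k\ge6$, then $\nei_K(n,d)\ge(n!)^{k^2-3k+4-o(1)}$.
\end{enumerate}
The error terms do not depend on $K$. In (ii), a single family of combinatorial types works for all~$K$.
\end{theorem}

\begin{proof}
Take $m=\lceil n/\log n\rceil$, and choose $N=n-O(m)$ so that there are $n$ vertices in total. Construction~\ref{con:odd} has
\[
(N!)^k\binom{\lfloor m^k/2\rfloor}{N+1}^{2k}=(n!)^{k+2k(k-1)-o(1)}
\]
inputs, and Construction~\ref{con:even} has at least
\[
(N!)^2\binom{m^{k-1}}{N}^{k-1}=(n!)^{2+(k-1)(k-2)-o(1)} .
\]
Now (i) follows from Proposition~\ref{prop:odd}, and (ii) from Propositions~\ref{prop:twist} and~\ref{prop:even}.
\end{proof}

\begin{theorem}\label{thm:lower}
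For $d\ge4$, there are at least $(n!)^{\alpha_d-o(1)}$ labeled types of simplicial $d$-polytopes with $n$ vertices. At least $(n!)^{\beta_d-o(1)}$ such types are inscribable.
\end{theorem}

\begin{proof}
Fix $L$, and take the largest $m$ for which Construction~\ref{con:all} has at most $n-2$ points. Extra dials bring the final number of vertices to $n$. Suppose that $e$ offsets vary for each of the $(L-2)m$ inner slots, counted over all planes. Each offset has at least $c_Lm^{k-1}$ values, for some $c_L>0$. Proposition~\ref{prop:all} then gives at least
\[
(N!)^k(2N)^{-km}\bigl(c_Lm^{k-1}\bigr)^{e(L-2)m}=(n!)^{\frac{k(L-1)+e(k-1)(L-2)}{L+6k}-o(1)}
\]
types. As $L\to\infty$, the fraction in the exponent tends to $k+e(k-1)$.

Let $d=2k$. Varying all offsets gives $e=d$, and hence the exponent $\alpha_d$. If we set $\zeta=0$ throughout plane $1$, then $e=d-1$ and $A$ lies on a parabolic cylinder. By Lemma~\ref{lem:cylinder} the perturbations can be chosen inscribable, which gives $\beta_d$.

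Let $d=2k+1$. The inscribable case is Theorem~\ref{thm:neighborly}(i). For the general case, choose two offsets $\zeta,\zeta'$ for every inner slot of plane~$1$. This gives configurations $A,A'\subset\RR^{2k}$ that differ only in the ordinate of the first plane. Call this coordinate $y$ in $A$ and $y'$ in $A'$. Keeping both $y$ and $y'$ gives a configuration in $\RR^{2k+1}$. Add the points $v,v'$ at infinity in the positive $y$ and $y'$ directions. A projective transformation turns the result into the vertex set of a polytope, which we perturb into general position.

Every function $f$ in the proof of Proposition~\ref{prop:all} has a positive coefficient at $y$. So the functions for $A$ are positive at $v$ and vanish at $v'$. The criterion \eqref{eq:test} therefore applies to $D_\nu\cup\{p,p',v'\}$ with the data of $A$, and likewise to $D_\nu\cup\{p,p',v\}$ with the data of $A'$. The same proof now recovers the offsets of both configurations, so we may take $e=2k+1=d$.
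\end{proof}

\section{Upper bounds}

Applied to all $(d+1)$-tuples of vertices, Theorem~\ref{thm:signs} gives the exponent $d^2$. We show that about $n^k$ polynomials suffice once each vertex has been located roughly, and that locating a vertex costs a factor of about~$n^k$.

\subsection{Covering caps}

Let $U\subset\RR^d$ be a set of at most $n^d$ points. Its \emph{caps} are the sets $V(x)=\{u\in U:\langle u,x\rangle>1\}$ for $x\in\RR^d$. There are $n^{O(1)}$ of them. The next lemma is a weak form of Matou\v{s}ek's shallow cutting lemma~\cite{MatousekShallow}, and its proof is the sampling argument of Clarkson and Shor~\cite{ClarksonShor}.

\begin{lemma}\label{lem:cover}
For every positive weight function $w$ on $U$ there is a family $\cF(w)$ of $O(n^k\log n)$ subsets of $U$ with the following property. Every cap $V$ lies in some $\bar V\in\cF(w)$ with
\[
w(\bar V)\le\lambda\bigl(w(V)+w(U)/n\bigr),
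\]
where $\lambda=O(\log n)$ does not depend on $w$.
\end{lemma}

\begin{proof}
Assume $w(U)=1$. For each power of two $r\le n$, we find $O(r^k\log n)$ sets of weight $O(\log n/r)$ such that every cap of weight at most $1/r$ lies in one of them. The union of these families is as required. For $r=1$, take $U$ itself.

For $r\ge2$, draw $r$ points independently according to $w$. Let $Q$ be the set of those $x$ for which $V(x)$ misses the sample, intersected with a fixed large simplex that contains a defining vector of every cap. The polytope $Q$ has at most $r+d+1$ facets, so it has a triangulation with $O(r^k)$ simplices. If $x$ lies in the simplex with vertices $x_0,\dots,x_d$, then $V(x)\subseteq V(x_0)\cup\dots\cup V(x_d)$.

With probability at least $7/8$, all caps that miss the sample have weight $O(\log n/r)$, and then so do all these unions. A given cap of weight at most $1/r$ misses the sample with probability at least $1/4$. So it lies in a union of weight $O(\log n/r)$ with probability at least $1/8$. With positive probability, $O(\log n)$ independent rounds cover all such caps.
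\end{proof}

We apply this repeatedly, changing the weights as in the method of Chazelle and Welzl~\cite{ChazelleWelzl}.

\begin{lemma}\label{lem:reweight}
Let $L\ge1$. There is a set of at most $(n!)^{k+o(1)}$ sequences $(\bar V_1,\dots,\bar V_n)$ of subsets of $U$, depending only on $n$, $L$ and the set system of caps, with the following property. Let $V_1,\dots,V_n$ be caps such that no point lies in more than $L$ of them. Then one of the sequences satisfies $V_i\subseteq\bar V_i$ for all $i$, and has no point in more than $O(L\log^2n)$ of its sets.
\end{lemma}

\begin{proof}
The conclusion of Lemma~\ref{lem:cover} concerns only the set system of caps. So we can fix a family $\cF(w)$ for every $w$ in a way that depends only on this system.

Put $\eta=1/(2\lambda(L+1))$ and $w_0\equiv1$. At step $i$, choose $\bar V_i\in\cF(w_{i-1})$, and obtain $w_i$ by multiplying the weights in $\bar V_i$ by $1+\eta$. This process can produce at most $\bigl(O(n^k\log n)\bigr)^n=(n!)^{k+o(1)}$ sequences.

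Given $V_1,\dots,V_n$, choose each $\bar V_i\supseteq V_i$ as in Lemma~\ref{lem:cover}. The weights never decrease, so
\begin{align*}
w_n(U)-|U|=\eta\sum_iw_{i-1}(\bar V_i)
&\le\eta\lambda\sum_i\Bigl(w_n(V_i)+\frac{w_n(U)}n\Bigr)\\
&\le\eta\lambda(L+1)\,w_n(U)=\frac{w_n(U)}2 .
\end{align*}
Hence $w_n(U)\le2|U|$. A point that lies in $t$ of the sets $\bar V_i$ has final weight $(1+\eta)^t$, which gives $t=O(\eta^{-1}\log n)=O(L\log^2n)$.
\end{proof}

\subsection{Counting face lattices}

\begin{theorem}\label{thm:upper}
For $d\ge4$, we have $\pol(n,d)\le(n!)^{\alpha_d+o(1)}$ and $\ins(n,d)\le(n!)^{\beta_d+o(1)}$.
\end{theorem}

\begin{proof}
Let $P$ be a $d$-polytope with vertices $p_1,\dots,p_n$, not necessarily simplicial. We encode its type in three steps.

\smallskip
\emph{Step 1: a sample.} There is a full-dimensional set $S$ of $O(n/\log n)$ vertices such that every open halfspace that misses $S$ contains at most $L=(d+1)\log^2n$ vertices. To find it, keep each vertex with probability $1/\log n$, take a union bound over the $O(n^d)$ subsets cut off by halfspaces, and add $d+1$ affinely independent vertices.

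Translate $P$ so that the origin is interior to $\conv S$. Let $Q=(\conv S)^\circ\supseteq P^\circ$ be the polar polytope, and let $U$ be its vertex set. We record the labels of $S$ and the orientations of its $(d+1)$-tuples. This determines the face lattice of $Q$. It also lets us express each $u\in U$ as a rational function, of bounded degree, of $d$ points of $S$. We then record the orientations of the $(d+1)$-tuples of $U\cup\{0\}$, which determine the caps of $U$.

These data are signs of $n^{O(1)}$ polynomials of bounded degree in $O(n/\log n)$ variables. By Theorem~\ref{thm:signs}, this step has $2^{O(n)}$ outcomes. For each outcome we fix a pulling triangulation of $Q$. It depends only on the face lattice and has $O(n^k)$ simplices.

\smallskip
\emph{Step 2: rough positions.} By the choice of $S$, each $u\in U$ lies in at most $L$ of the caps $V(p_i)$. We record a sequence $(\bar V_i)$ given by Lemma~\ref{lem:reweight}. This step has at most $(n!)^{k+o(1)}$ outcomes.

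For a $d$-simplex $\Delta$ of the triangulation, let $C_\Delta$ contain all $i$ such that $\bar V_i$ contains a vertex of $\Delta$. Add to it the labels of the at most $d+1$ points of $S$ whose polar facet of $Q$ contains a facet of $\Delta$. The sets $C_\Delta$ are determined by the recorded data and have size $O(\log^4n)$. They have two properties:
\begin{enumerate}[(a)]
\item If $u\in\Delta$ and $i\notin C_\Delta$, then $\langle u,p_i\rangle\le1$.
\item If $u\in Q$ and $\langle u,p_i\rangle=1$, then $i\in C_\Delta$ for some $\Delta$ containing $u$.
\end{enumerate}
Property (a) holds at the vertices of $\Delta$, and hence on $\Delta$. Suppose that (b) fails. By (a), the function $\langle\cdot,p_i\rangle$ has a local maximum on $Q$ at $u$, and thus a global one. So $p_i\in\conv S$, and $p_i\in S$ because it is a vertex of $P$. But then $u$ lies in the facet of $Q$ polar to $p_i$. That facet is covered by facets of simplices $\Delta$ with $i\in C_\Delta$, a contradiction.

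\smallskip
\emph{Step 3: local signs.} For every nonempty face $\tau$ of the triangulation, fix a $d$-simplex $\Delta(\tau)\supseteq\tau$. A \emph{candidate} is a pair $(\tau,I)$ with $I\subseteq C_{\Delta(\tau)}$ and $|I|=\dim\tau$. Call it \emph{valid} if the equations $\langle u,p_i\rangle=1$ for $i\in I$ have a unique solution $u$ in the affine hull of $\tau$, and this solution lies both in the relative interior of $\tau$ and in $P^\circ$. A valid candidate defines the face $\{i:\langle u,p_i\rangle=1\}$ of $P$, which may be empty.

Every facet of $P$ arises in this way. Indeed, the corresponding vertex $u$ of $P^\circ$ lies in the relative interior of some $\tau$. It is a vertex of $P^\circ\cap\tau$, and by (a) this set is cut out of $\tau$ by the inequalities indexed by $C_{\Delta(\tau)}$.

For each candidate, consider the determinant of its linear system, the barycentric coordinates of $u$ in $\tau$, and the numbers $\langle u,p_i\rangle-1$ for all $\Delta\supseteq\tau$ and $i\in C_\Delta$. By Cramer's rule, these are rational functions of bounded degree in the coordinates of the vertices. We record the signs of their numerators and denominators. By (a) these signs tell which candidates are valid, and by (b) they give the faces that the valid candidates define. The maximal ones among these faces are the facets of $P$, so the type of $P$ is determined.

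Each $\Delta$ has fewer than $2^{d+1}$ nonempty faces. So we have used $n^k(\log n)^{O(1)}$ polynomials, and their list depends only on the first two steps. If the vertices are described by $v=\Theta(n)$ real parameters, then by Theorem~\ref{thm:signs} the third step has at most $n^{(k-1)v+o(n)}$ outcomes.

In general, $v=dn$. If the vertices lie on a unit sphere, then inverse stereographic projection expresses each of them rationally in terms of $d-1$ parameters and the center of the sphere. In that case we can take $v=(d-1)n+d$. Multiplying the numbers of outcomes of the three steps gives both bounds.
\end{proof}

\begin{corollary}\label{cor:main}
Fix $d\ge4$ and let $k=\lfloor d/2\rfloor$. As $n\to\infty$,
\[
\pol(n,d)=(n!)^{k+d(k-1)+o(1)},\qquad\ins(n,d)=(n!)^{k+(d-1)(k-1)+o(1)},
\]
and the same holds when only simplicial polytopes are counted. The second expression is also the number of labeled types of Delaunay triangulations of $n$ points in $\RR^{d-1}$. For odd $d$, it is moreover the number of labeled types of inscribable neighborly $d$-polytopes with $n$ vertices.
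\end{corollary}

\begin{proof}
The statements about polytopes follow from Theorems~\ref{thm:neighborly}, \ref{thm:lower} and~\ref{thm:upper}. By~\cite{Brown}, the Delaunay subdivisions of $n$ points in $\RR^{d-1}$ are the complexes of faces that avoid the last vertex in inscribed $d$-polytopes with $n+1$ vertices. The type of the polytope determines this complex. If the polytope is simplicial, then the complex is a triangulation, and coning over its boundary recovers the type of the polytope.
\end{proof}

\section{Final observations}

\subsection{Unlabeled types}
A combinatorial automorphism of a polytope is determined by the image of one complete flag, so there are $O(n^k)$ automorphisms. Hence all our results hold for unlabeled types with the exponents lowered by one.

\subsection{Other convex bodies}
A pyramid has its vertices in two parallel hyperplanes. By Lemma~\ref{lem:cylinder}, every simplicial $(d-1)$-polytope is therefore combinatorially a vertex figure of a $K$-inscribed $d$-polytope. So for every strictly convex body $K\subset\RR^d$ with $d\ge5$, the number of $K$-inscribable types lies between $(n!)^{\alpha_{d-1}-o(1)}$ and $(n!)^{\alpha_d+o(1)}$. Both exponents are $d^2/2-O(d)$.

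\subsection{Neighborly polytopes}
For odd $d$, the exponent for all neighborly polytopes, inscribable or not, lies between $\beta_d$ and $\alpha_d=\beta_d+k-1$. For even $d$ the gap is wider: our bounds are $d^2/4-O(d)$ and $d^2/2-O(d)$, with or without inscribability. We do not know the true leading constant. Nor do we know whether there are more than $(n!)^{2+o(1)}$ labeled neighborly $4$-polytopes.

\end{document}
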